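\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ha}{\mathcal{H}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\wind}{wind}

\begin{document}
\title{The Almgren--Lieb Linear Law in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded $C^1$ domain with connected boundary and $\N$ a closed manifold with finite fundamental group. We prove that every minimizing harmonic map $u:\Omega\to\N$ with boundary values $\varphi$ satisfies
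$$\Ha^{n-3}(\sing u)\le C\int_{\partial\Omega}|\nabla\varphi|^2 .$$
The exponent $2$ is optimal; the estimate was known with the exponent $n-1$. As applications of the method we obtain a weak $L^3$ bound for $\nabla u$ up to the boundary when $\N$ is simply connected, and we show that the estimate can fail when the fundamental group is infinite.
\end{abstract}

\maketitle
\noindent MSC2020 Classification: \emph{58E20, 35B65, 46E35}\\
Keywords: \emph{Harmonic maps, Singular set, Boundary regularity}

\section{Introduction}
This article is about the size of the singular set of a minimizing harmonic map, estimated from the boundary values alone. The sharp estimate in dimension three is the linear law of Almgren and Lieb (\cite{AL}). We show that the same law, with the same boundary energy, holds in all dimensions (see Theorem \ref{main}).

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded domain and $\N\subset\R^\nu$ a smooth closed connected submanifold. A map $u\in W^{1,2}(\Omega,\N)$ is \emph{minimizing} if it has the least Dirichlet energy among the maps of $W^{1,2}(\Omega,\N)$ with the same trace $\varphi$. Schoen and Uhlenbeck (\cite{SU1}) proved that $u$ is smooth outside a relatively closed set $\sing u\subset\Omega$ of dimension at most $n-3$. Topology does not limit the size of this set: Hardt and Lin (\cite{HL1}) found boundary maps $S^2\to S^2$ of degree zero whose minimizers have arbitrarily many singular points.

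In 1988 Almgren and Lieb (\cite{AL}) proved, for smooth domains in $\R^3$ and $\N=S^2$, that
\begin{equation}\label{ALlaw}
\#\sing u\le C(\Omega)\int_{\partial\Omega}|\nabla\varphi|^2 .
\end{equation}
No $W^{1,q}$ norm with $q<2$ can be used here, see Mazowiecka--Strzelecki (\cite{MS}).

Higher dimensions became accessible when Naber and Valtorta (\cite{NV}) bounded $\Ha^{n-3}(\sing u)$ locally in the interior. Using their theorem, Mazowiecka, Mi\'skiewicz and Schikorra (\cite{MMS}) showed for smooth domains and finite $\pi_1(\N)$ that
\begin{equation}\label{MMSlaw}
\Ha^{n-3}(\sing u)\le C\int_{\partial\Omega}|\nabla\varphi|^{n-1}.
\end{equation}
When $n=3$ they also replaced the right hand side by the $W^{2/p,p}$ energy
\begin{equation}\label{Ep}
E_p(\varphi):=\int_{\partial\Omega}\int_{\partial\Omega}\frac{|\varphi(y)-\varphi(z)|^p}{|y-z|^{n+1}}\,dy\,dz
\end{equation}
in the range $2<p<4$.

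For $n\ge4$ the two sides of \eqref{MMSlaw} scale differently. Moreover its right hand side is infinite for the model singularity $x'/|x'|$, $x=(x',x'')\in\R^3\times\R^{n-3}$, on the unit ball. The energies which scale like $\Ha^{n-3}$ are those in \eqref{ALlaw} and \eqref{Ep}. Whether they control the singular set for $n\ge4$ is left open by \cite{MMS}, and we know of no later work which decides it. Our main result gives the answer:

\begin{thm}\label{main}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded $C^1$ domain with connected boundary and let $\pi_1(\N)$ be finite. Then every minimizing map $u\in W^{1,2}(\Omega,\N)$ with trace $\varphi$ satisfies
\begin{equation}\label{lawp}
\Ha^{n-3}(\sing u)\le C(\Omega,\N,p)\,E_p(\varphi)\qquad\text{for all }2<p<\infty,
\end{equation}
and, if $\varphi\in W^{1,2}(\partial\Omega,\N)$,
\begin{equation}\label{law}
\Ha^{n-3}(\sing u)\le C(\Omega,\N)\int_{\partial\Omega}|\nabla\varphi|^2 .
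\end{equation}
For every $n\ge3$ and $q<2$, \eqref{law} with $|\nabla\varphi|^q$ in place of $|\nabla\varphi|^2$ is false for maps from the ball to $S^2$.
\end{thm}

For $p\ge4$, \eqref{lawp} goes beyond \cite{MMS} in dimension three as well.

Our proof follows the scheme by which Karmakar and Sandeep (\cite{KS}), after Adimurthi and Tintarev (\cite{AT}), obtained the Adams inequality on the hyperbolic space. They cover the space with bounded multiplicity by hyperbolic translates of one set. A small energy estimate handles the good translates, a uniform estimate handles each bad one, and an invariant energy counts the bad ones.

Here the translates are Whitney balls, which have a fixed size in the hyperbolic type metric $|dx|/\dist(x,\partial\Omega)$, and the uniform estimate is that of \cite{NV}. The difficulty lies in the counting, because each boundary point lies below infinitely many balls. In \cite{AL} and \cite{MMS} this is met by a study of ``hot spots'' of $\varphi$ and a combinatorial argument. We show instead that a ball is free of singularities once $\varphi$ is nearly constant below it outside a set of small capacity (Lemma \ref{capacity}). This condition can be tested with a seminorm of lower order than \eqref{Ep}, and the sum over all scales then becomes a geometric series.

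In Section 5.1 we use the same covering to bound $\nabla u$ in $L^{3,\infty}(\Omega)$, see Theorem \ref{gradient}. In Section 5.2 we show that the assumption on $\pi_1(\N)$ cannot be removed from Theorem \ref{main}.

\section{Notations and Preliminaries}
\subsection{Notations}
We write $B_r(x)$ for balls, $B_r^+=B_r(0)\cap\R^n_+$ and $d(x)=\dist(x,\partial\Omega)$. Integrals over subsets of $\partial\Omega$ are taken with respect to $\Ha^{n-1}$. The convex hull of $\N$ is denoted by $\mathcal C$. The constants $C,c>0$ may change from line to line, but they never depend on the map.

For $a\in\partial\Omega$ take orthonormal coordinates centred at $a$ in which the inner normal is $e_n$, and let $Z_R(a)=\{|(x_1,\dots,x_{n-1})|<R,\ |x_n|<R\}$. Put
$$\Omega_R(a)=\Omega\cap Z_R(a),\qquad \Gamma_R(a)=\partial\Omega\cap Z_R(a).$$
Fix $R_0>0$ such that, inside every $Z_{R_0}(a)$, the domain is the region above the graph of a function with gradient at most $\frac12$. Since $\partial\Omega$ is compact and $C^1$, the dilations of $\Omega$ about arbitrary boundary points, by factors tending to infinity, converge locally to $\R^n_+$ in these coordinates.

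The capacity $\capa E$ of $E\subset\R^n$ is the infimum of $\int|\nabla\psi|^2$ over the functions $\psi\in W^{1,2}(\R^n,[0,1])$ which equal $1$ on an open set containing $E$. It is countably subadditive and $\capa B_r=Cr^{n-2}$.

\subsection{Minimizing maps}
The next lemma lists the facts we use from the regularity theory. Part (i) is from \cite{SU1} and part (ii) from \cite{Lu}; see also \cite[Chapter 2]{Si}. Part (iii) is from \cite{NV} and part (iv) is \cite[Theorem 5.7]{HL2}.

\begin{lem}\label{known}
\textup{(i).} There is $\varepsilon_0>0$ such that, if $u$ is minimizing in $B_r$ and $r^{2-n}\int_{B_r}|\nabla u|^2\le\varepsilon_0$, then $u$ is smooth in $B_{r/2}$ and $\sup_{B_{r/2}}|\nabla u|^2\le C\fint_{B_r}|\nabla u|^2$.

\textup{(ii).} A sequence of minimizing maps in $B_r$ with bounded energies has a subsequence which converges in $W^{1,2}(B_s)$, for every $s<r$, to a map minimizing in $B_s$.

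\textup{(iii).} If $u$ is minimizing in $B_r$ and $r^{2-n}\int_{B_r}|\nabla u|^2\le M$, then
$$\Ha^{n-3}(\sing u\cap B_{r/2})+\sup_{\lambda>0}\lambda^3\big|\{x\in B_{r/2}:|\nabla u|>\lambda\}\big|\le C(n,\N,M)\,r^{n-3}.$$

\textup{(iv).} A minimizing map in $B_1^+$ which is homogeneous of degree zero and constant on the flat part of the boundary is constant.
\end{lem}

When $\pi_1(\N)$ is finite, the universal Riemannian covering $\pi:\widetilde\N\to\N$ is compact, and we embed $\widetilde\N$ isometrically in a Euclidean space. If $G$ is bi-Lipschitz equivalent to a ball, every $u\in W^{1,2}(G,\N)$ has a lift $\tilde u\in W^{1,2}(G,\widetilde\N)$, with $\pi\circ\tilde u=u$ and $|\nabla\tilde u|=|\nabla u|$ (see \cite{BC}). The lift of a minimizing map is minimizing, since competitors can be projected by $\pi$.

\section{Comparison maps and a truncated energy}
In the two lemmas of this section $\N$ is simply connected and $G\subset\R^n$ is a bounded Lipschitz domain. The first one is the averaging argument of Hardt, Kinderlehrer and Lin (\cite{HKL}, \cite{HL2}), arranged so that its constant tends to $1$ near $\N$.

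\begin{lem}\label{projection}
There is $C_0=C_0(\N)$ such that, if $u$ is minimizing in $G$ and $w\in u+W_0^{1,2}(G,\R^\nu)$, then
\begin{equation}\label{star}
\int_G|\nabla u|^2\le\int_G W(w)|\nabla w|^2,\qquad W(y):=1+C_0\min\{1,\dist(y,\N)\}.
\end{equation}
\end{lem}
\begin{proof}
Let $Q$ be an open cube containing $\mathcal C$. Since $\N$ is simply connected, there are a closed set $X$, disjoint from $\N$ and contained in finitely many planes of codimension three, and a locally Lipschitz retraction $P:Q\setminus X\to\N$ with $|\nabla P|\le C/\dist(\cdot,X)$ (see \cite[Section 6]{HL2} and \cite[Section 2]{BPV}).

Choose $\sigma<\dist(\mathcal C,\partial Q)$ such that the closed $4\sigma$-neighbourhood of $\N$ lies in $Q\setminus X$ and carries a smooth nearest point projection $\Pi$. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ where $\dist(\cdot,\N)\le\sigma$ and to $1$ where $\dist(\cdot,\N)\ge2\sigma$. For $y\in\mathcal C$ and $|\xi|<\sigma$ set
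$$P_\xi(y)=P\big((1-\chi(y))\Pi(y)+\chi(y)(y-\xi)\big).$$
The local Lipschitz constant $L_\xi(y)$ of $P_\xi$ is at most $1+C\dist(y,\N)$ when $\dist(y,\N)<\sigma$, because $P_\xi=\Pi$ there. It is at most $C$ when $\dist(y,\N)\le2\sigma$, and at most $C/\dist(y-\xi,X)$ elsewhere. As $X$ has codimension three, we get for a suitable $C_0$
$$\fint_{|\xi|<\sigma}L_\xi(y)^2\,d\xi\le W(y),\qquad |P_\xi(y)-y|\le C\dist(y,\N).$$

Let $v:\overline G\to\R^\nu$ be Lipschitz and let $v'$ be its nearest point projection to $\mathcal C$. Then $W(v')|\nabla v'|^2\le W(v)|\nabla v|^2$. For each segment $\ell$ the set $v'(\ell)-X$ is Lebesgue null. Hence, for almost every $\xi$, the map $P_\xi\circ v'$ is locally Lipschitz on almost every line parallel to an axis. Averaging in $\xi$ we find $\hat v=P_\xi\circ v'\in W^{1,2}(G,\N)$ with
\begin{equation}\label{hat}
\int_G|\nabla\hat v|^2\le\int_GW(v)|\nabla v|^2,\qquad|\hat v-v|\le C\dist(v,\N).
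\end{equation}
Now approximate $w$ in $W^{1,2}$ by Lipschitz maps $v_k$. A weak limit $\hat w$ of the $\hat v_k$ satisfies \eqref{hat} with $v=w$. Since $\dist(w,\N)$ has zero trace, $\hat w$ has the same trace as $u$, and \eqref{star} follows from minimality.
\end{proof}

For $\delta\ge0$ let $T_\delta(y)=(|y|-\delta)_+\,y/|y|$, with $T_\delta(0)=0$. The next inequality ignores the oscillations of the boundary values inside a ball of radius $\delta$, however large their energy is.

\begin{lem}\label{truncated}
Let $u$ be minimizing in $G$, $b\in\mathcal C$ and $0\le\delta\le1/C_0$. Let $\eta\in W^{1,2}(G,[0,1])$ have zero trace at almost every point of $\partial G$ where the trace of $u$ satisfies $|u-b|>\delta$. Then
\begin{equation}\label{cacc}
\int_{\{\eta=1\}}|\nabla T_\delta(u-b)|^2\le C(\N)\int_G|T_\delta(u-b)|^2|\nabla\eta|^2 .
\end{equation}
\end{lem}
\begin{proof}
Write $u-b=\rho\omega$ with $\rho=|u-b|$, and denote the integral on the right of \eqref{cacc} by $A$. Define
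$$e=\big(|\nabla\rho|^2+(\rho^2-\delta^2)|\nabla\omega|^2\big)\mathbf 1_{\{\rho>\delta\}},$$
so that $|\nabla T_\delta(u-b)|^2\le e\le|\nabla u|^2$. The map $w=u-\eta T_\delta(u-b)$ is admissible in \eqref{star}, and $\dist(w,\N)\le(\rho-\delta)_+$.

Where $\rho\le\delta$ or $\eta=0$ we have $W(w)|\nabla w|^2=|\nabla u|^2$ almost everywhere. Where $\rho>\delta$ and $\eta=1$ we have $w=b+\delta\omega$. Since $C_0\delta^2\le(\rho+\delta)/2$, this gives
$$|\nabla u|^2-W(w)|\nabla w|^2\ge e-C_0\delta^2(\rho-\delta)|\nabla\omega|^2\ge\tfrac12e .$$
On the remaining set, $|\nabla w|^2\le2|\nabla\rho|^2+2(\rho-\delta)^2|\nabla\eta|^2+\rho^2|\nabla\omega|^2$. As $\rho\le\diam\N$, there
\begin{align*}
W(w)|\nabla w|^2-|\nabla u|^2&\le C|\nabla\rho|^2+C(\rho-\delta)^2|\nabla\eta|^2+C_0(\rho-\delta)\rho^2|\nabla\omega|^2\\
&\le Ce+C(\rho-\delta)^2|\nabla\eta|^2 .
\end{align*}
Thus \eqref{star} yields $\int_{\{\eta=1\}}e\le C\int_{\{0<\eta<1\}}e+CA$.

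For $0\le s<t\le1$ apply this with $\min\{1,(\eta-s)_+/(t-s)\}$ in place of $\eta$. The bounded function $f(t)=\int_{\{\eta\ge t\}}e$ then satisfies
$$f(t)\le\vartheta f(s)+(t-s)^{-2}A,\qquad\vartheta=\tfrac C{C+1}<1 .$$
Iterating along $t_j=\gamma^j$, where $\vartheta<\gamma^2<1$, we obtain $f(1)\le CA$.
\end{proof}

Suppose now that $\pi_1(\N)$ is only finite and that $u$ is minimizing in a ball $B_r$. Applying \eqref{cacc} with $\delta=0$ to a lift $\tilde u$, we recover the universal bound of \cite{HKL}: for every $b\in\widetilde\N$,
\begin{equation}\label{universal}
r^{2-n}\int_{B_{r/2}}|\nabla u|^2\le C\fint_{B_r}|\tilde u-b|^2\le C(n,\N).
\end{equation}

\section{Proof of the linear law}
We first construct the covering and prove a Liouville theorem. From the latter we derive a local regularity criterion, which is then applied on each ball of the covering.

\subsection{Basic lemmas}
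\begin{lem}\label{cover}
There are countably many points $x_i\in\Omega$ such that, with $d_i=d(x_i)$,

\textup{(i).} the balls $V_i=B_{d_i/8}(x_i)$ cover $\Omega$ with multiplicity at most $C(n)$;

\textup{(ii).} for $y\in\R^n$, $r>0$ and $L\ge1$, at most $C(n)L^n$ indices satisfy $r\le d_i<2r$ and $|x_i-y|\le Ld_i$.
\end{lem}
\begin{proof}
Vitali's lemma gives disjoint balls $B_{d_i/40}(x_i)$ such that the $V_i$ cover $\Omega$. A comparison of volumes gives (ii). The bound on the multiplicity follows from (ii), since $\frac89d(x)\le d_i\le\frac87d(x)$ when $x\in V_i$.
\end{proof}

The next lemma is close to the uniform boundary regularity arguments of \cite{AL} and \cite{MMS}. We need it with minimality assumed only in the interior.

\begin{lem}\label{liouville}
Let $\N$ be simply connected and let $u:\R^n_+\to\N$ be minimizing in every ball compactly contained in $\R^n_+$. Suppose that $\int_{B_L^+}|\nabla u|^2\le ML^{n-2}$ for all $L\ge1$ and that $u$ has constant trace $b$. Then $u\equiv b$.
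\end{lem}
\begin{proof}
We first show that $u$ is minimizing in each $B_L^+$. Let $v$ be a competitor and take $\phi_j\in C_c^\infty(B_L^+,\R^\nu)$ converging to $v-u$ in $W^{1,2}$. The support of $\phi_j$ lies in a ball compactly contained in $\R^n_+$. Using \eqref{star} in that ball we get
$$\int_{B_L^+}|\nabla u|^2\le\int_{B_L^+}W(u+\phi_j)|\nabla(u+\phi_j)|^2\longrightarrow\int_{B_L^+}|\nabla v|^2 .$$

Let $\theta(L)=L^{2-n}\int_{B_L^+}|\nabla u|^2$. Since the trace is constant, we may compare $u$ with the homogeneous extension of its values on $\partial B_L\cap\R^n_+$. This gives
$$\theta'(L)\ge L^{2-n}\int_{\partial B_L\cap\R^n_+}|\partial_ru|^2\quad\text{for almost every }L.$$
So $\theta$ is nondecreasing and $\int_{\R^n_+\setminus B_1}|x|^{2-n}|\partial_ru|^2\le M$.

By Lemma \ref{known}(ii), a subsequence of $u_j(x)=u(jx)$ converges, weakly in each $W^{1,2}(B_L^+)$, to a map $u_*$ which satisfies all the hypotheses of the lemma. The last integral bound shows that $\partial_ru_*=0$. By the first step and Lemma \ref{known}(iv), $u_*\equiv b$. Now \eqref{cacc} with $\delta=0$ gives, along the subsequence,
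$$\theta(j/2)\le C\int_{B_1^+}|u_j-b|^2\longrightarrow0 .$$
Hence $\theta\equiv0$.
\end{proof}

To pass to the universal covering we use an argument of Mironescu and Van Schaftingen (\cite{MV}), which we include in the form needed here.

\begin{lem}\label{lift}
Let $\pi_1(\N)$ be finite, $p>2$, $D\subset\R^m$ a ball, $\tilde f\in W^{1/2,2}(D,\widetilde\N)$ and $f=\pi\circ\tilde f$. Then
$$\int_D\int_D\frac{|\tilde f(y)-\tilde f(z)|^p}{|y-z|^{m+3/2}}\le C(\N,p)\int_D\int_D\frac{|f(y)-f(z)|^p}{|y-z|^{m+3/2}} .$$
\end{lem}
\begin{proof}
Both sides, and the square of the $W^{1/2,2}$ seminorm, are integrals over all lines of their one dimensional versions. So we may assume that $m=1$ and that the right hand side is finite. By the fractional Morrey inequality $f$ is continuous and
$$\big(\osc_{[y,z]}f\big)^p\le C|y-z|^{1/4}\int_y^z\int_y^z\frac{|f(s)-f(t)|^p}{|s-t|^{9/4}}\,ds\,dt .$$

There are finitely many continuous lifts of $f$, so one of them, $f_1$, agrees with $\tilde f$ on a set of positive measure. The points of a fibre are uniformly separated, so the indicator function of $\{\tilde f=f_1\}$ is a Lipschitz function of $\tilde f-f_1$. It therefore has vanishing mean oscillation and is constant (see \cite{BN}). Thus $\tilde f=f_1$ almost everywhere.

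We have $|f_1(y)-f_1(z)|\le C\osc_{[y,z]}f$. For small oscillation this holds because $\pi$ is a local isometry, and otherwise because $\widetilde\N$ is bounded. The lemma now follows from Fubini's theorem and $\iint_{\{y<s<t<z\}}|y-z|^{-9/4}\,dy\,dz\le C|s-t|^{-1/4}$.
\end{proof}

\subsection{Local estimates}
In this subsection $x\in\Omega$, and $a\in\partial\Omega$ is a point with $|x-a|=d(x)$.

\begin{lem}\label{capacity}
Let $\N$ be simply connected. For every $\tau>0$ there are $\Lambda\ge2$ and $\varepsilon>0$, depending only on $\tau,\Omega,\N$, with the following property. Let $R=\Lambda d(x)\le R_0$ and let $u$ be minimizing in $\Omega_R(a)$, with trace $\varphi$ on $\Gamma_R(a)$. Suppose that there are $b\in\mathcal C$ and a set $E$ with
$$\capa E\le\varepsilon R^{n-2},\qquad|\varphi-b|\le\varepsilon\ \text{ almost everywhere on }\Gamma_R(a)\setminus E .$$
Then $u$ is smooth in $B_{d(x)/4}(x)$ and $|u(x)-b|\le\tau$.
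\end{lem}
\begin{proof}
Suppose that the statement fails for $\Lambda=k$ and $\varepsilon=\varepsilon_k=k^{-n}$, for every $k\ge2$. Rescale the counterexamples so that $a=0$ and $x=e_n$. We obtain maps $u_k$ minimizing in domains $G_k$ which converge locally to $\R^n_+$, points $b_k$, and sets $E_k$ with $\capa E_k\le k^{-2}$. Choose $\psi_k\in W^{1,2}(\R^n,[0,1])$, equal to $1$ near $E_k$, with $\int|\nabla\psi_k|^2\to0$.

Pass to a subsequence such that $b_k\to b$ and, by the Sobolev inequality, $\psi_k\to0$ almost everywhere. By \eqref{universal} and Lemma \ref{known}(ii) we may also assume that $u_k\to u$ in $W^{1,2}_{loc}(\R^n_+)$ and almost everywhere, where $u$ is minimizing in every ball compactly contained in $\R^n_+$.

Fix $L\ge1$ and $\zeta\in C_c^\infty(B_{2L},[0,1])$ with $\zeta=1$ on $B_L$ and $|\nabla\zeta|\le2/L$. For large $k$ put
$$\eta_k=\zeta(1-\psi_k),\qquad v_k=(2\eta_k-1)_+\,T_{\varepsilon_k}(u_k-b_k).$$
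Then $v_k\in W_0^{1,2}(G_k,\R^\nu)$, and we extend it by zero. Lemma \ref{truncated}, applied with the function $\min\{2\eta_k,1\}$, gives
\begin{align*}
\int_{\R^n}|\nabla v_k|^2&\le C\int_{\R^n}|\nabla\eta_k|^2+2\int_{G_k\cap\{\eta_k\ge1/2\}}|\nabla T_{\varepsilon_k}(u_k-b_k)|^2\\
&\le C\int_{\R^n}|\nabla\eta_k|^2\le CL^{n-2}+o(1).
\end{align*}
Almost everywhere in $B_L$ we have $v_k\to(u-b)\mathbf 1_{\R^n_+}$. Hence this function belongs to $W^{1,2}(B_L)$ and has energy at most $CL^{n-2}$. In particular $u$ has trace $b$, and Lemma \ref{liouville} shows that $u\equiv b$.

By Lemma \ref{known}(i), for large $k$ the maps $u_k$ are smooth in $B_{1/4}(e_n)$, and they converge uniformly to $b$ there. This contradicts their choice.
\end{proof}

Taking $E=\emptyset$, we see in particular that such a map is continuous at each boundary point at which $\varphi$ is continuous.

Next we test the hypothesis of Lemma \ref{capacity} with a seminorm of order $3/(2p)$. Fix $p>2$ and define
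$$d\mu_\varphi=\frac{|\varphi(y)-\varphi(z)|^p}{|y-z|^{n+1/2}}\,dy\,dz,\qquad\beta_\varphi(a,R)=R^{5/2-n}\,\mu_\varphi\big(\Gamma_{2R}(a)\times\Gamma_{2R}(a)\big).$$
The quantity $\beta_\varphi$ is invariant under dilations.

\begin{lem}\label{good}
Let $\pi_1(\N)$ be finite. For every $\tau>0$ there are $\Lambda\ge2$ and $\varepsilon_1>0$ with the following property. If $u$ is minimizing in $\Omega$ with trace $\varphi$, $R=\Lambda d(x)\le R_0/2$ and $\beta_\varphi(a,R)\le\varepsilon_1$, then $u$ is smooth in $B_{d(x)/4}(x)$ and
\begin{equation}\label{close}
\fint_{\Gamma_{2R}(a)}|u(x)-\varphi(y)|\,dy\le\tau .
\end{equation}
\end{lem}
\begin{proof}
Rescale so that $R=1$, and identify $\Gamma_2(a)$, by projection, with the ball $D_2\subset\R^{n-1}$. Lift $u$ on $\Omega_2(a)$. The trace $\tilde\varphi$ of the lift lies in $W^{1/2,2}$, so $\beta_{\tilde\varphi}\le C\beta_\varphi$ by Lemma \ref{lift}. Since $\pi$ is Lipschitz, we may therefore assume that $\N$ is simply connected. Take $\Lambda$ and $\varepsilon$ from Lemma \ref{capacity} for $\tau/2$.

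Let $b$ be the mean of $\varphi$ on $D_2$ and $\varphi_{y,r}$ its mean on $D_r(y)$. For $y\in D_1$ and $r\le1$, Jensen's inequality gives
\begin{equation}\label{mean}
|\varphi_{y,1}-b|\le C\fint_{D_2}|\varphi-b|\le C\varepsilon_1^{1/p}
\end{equation}
and
$$|\varphi_{y,r/2}-\varphi_{y,r}|^p\le Cr^{1/2}\cdot r^{2-n}\mu_\varphi\big(D_r(y)\times D_r(y)\big).$$
Taking $p$-th roots and summing over dyadic $r$, we find at each Lebesgue point $y\in D_1$
$$|\varphi(y)-\varphi_{y,1}|^p\le C\sup_{r\le1}r^{2-n}\mu_\varphi\big(D_r(y)\times D_r(y)\big).$$

Let $E$ be the set of Lebesgue points in $D_1$ where $|\varphi-b|>\varepsilon$. If $\varepsilon_1$ is small, then by \eqref{mean} each $y\in E$ has a radius $r\le1$ with $r^{n-2}\le C\varepsilon^{-p}\mu_\varphi(D_r(y)\times D_r(y))$. Select disjoint balls of this kind, with radii $r_j$, whose fivefold enlargements cover $E$. Then, viewing $E$ as a subset of $\partial\Omega$,
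$$\capa E\le C\sum_jr_j^{n-2}\le C\varepsilon^{-p}\varepsilon_1 .$$
For small $\varepsilon_1$ Lemma \ref{capacity} applies, and \eqref{close} follows from \eqref{mean}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\delta>0$ be a small number depending only on $n$ and $\N$, to be fixed below. Choose $\tau>0$ so that points of $\N$ at Euclidean distance at most $2\tau$ have geodesic distance less than $\delta$. Take $\Lambda,\varepsilon_1$ from Lemma \ref{good} and put $r_1=R_0/(2\Lambda)$. Let $V_i$ be the balls of Lemma \ref{cover} and $a_i$ a boundary point nearest to $x_i$. By \eqref{universal} and Lemma \ref{known}(iii),
\begin{equation}\label{each}
\Ha^{n-3}(\sing u\cap V_i)\le Cd_i^{\,n-3}\quad\text{for every }i .
\end{equation}
Define the set of bad indices
$$I_u=\{i: d_i\le r_1,\ \beta_\varphi(a_i,\Lambda d_i)>\varepsilon_1\}.$$

\noindent\textbf{Claim 1:} $\sum_{i\in I_u}d_i^{\,n-3}\le CE_p(\varphi)$.

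Write $\Gamma_i=\Gamma_{2\Lambda d_i}(a_i)$. If $y,z\in\Gamma_i$, then $d_i\ge|y-z|/(8\Lambda)$ and $|x_i-y|\le5\Lambda d_i$. By Lemma \ref{cover}(ii), for fixed $y,z$ each dyadic range of $d_i$ contains a bounded number of such indices. Hence
$$\sum_{i:\ y,z\in\Gamma_i}d_i^{-1/2}\le C|y-z|^{-1/2}.$$
Consequently
$$\varepsilon_1\sum_{i\in I_u}d_i^{\,n-3}\le C\sum_{i\in I_u}d_i^{-1/2}\mu_\varphi(\Gamma_i\times\Gamma_i)\le C\iint\frac{d\mu_\varphi(y,z)}{|y-z|^{1/2}}=CE_p(\varphi),$$
which is the claim.

If $d_i\le r_1$ and $i\notin I_u$, then $V_i$ contains no singular point, by Lemma \ref{good}. So the balls with $d_i\le r_1$ contribute at most $CE_p(\varphi)$ to $\Ha^{n-3}(\sing u)$. The other balls are finite in number and lie in $G=\{x\in\Omega:d(x)>r_1/2\}$. By \eqref{each} they contribute at most $C$. Thus \eqref{lawp} is a consequence of the following.

\smallskip
\noindent\textbf{Claim 2:} There is $\varepsilon_2>0$, independent of $u$, such that $u$ is smooth in $G$ whenever $E_p(\varphi)\le\varepsilon_2$.

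Choose a value $b\in\N$ of $\varphi$ with $\int_{\partial\Omega}|\varphi-b|^p\le CE_p(\varphi)$. For $x\in\partial G$ we have $\Lambda d(x)=R_0/4$ and $\beta_\varphi(a,R_0/4)\le CE_p(\varphi)$. If $\varepsilon_2$ is small, Lemma \ref{good} shows that $u$ is smooth near $x$ and $|u(x)-b|\le2\tau$. So $\dist_\N(u,b)<\delta$ near $\partial G$.

We now use the maximum principle of Jost (\cite{J}). Define $S:\N\to\N$ by
$$S(\exp_bt\omega)=\exp_b\big(\min\{t,(3\delta-t)/2\}\,\omega\big),\qquad|\omega|=1,\ 0\le t\le3\delta,$$
and $S=b$ elsewhere. For small $\delta$, the map $S$ is the identity on the closed geodesic ball of radius $\delta$ about $b$ and has local Lipschitz constant less than $1$ outside it. Replacing $u$ by $S\circ u$ in $G$, we see from minimality that $\nabla u=0$ almost everywhere on $G\cap\{\dist_\N(u,b)>\delta\}$. The function $(\dist_\N(u,b)-\delta)_+$ thus has zero gradient and compact support in $G$, so it vanishes there.

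On any ball in $G$, the map $u$ therefore has a lift with values in a geodesic ball of radius $\delta$. The left hand side of \eqref{universal} is then at most $C\delta^2$. We fix $\delta$ so small that Lemma \ref{known}(i) applies, and the claim follows.

\smallskip
To deduce \eqref{law}, let $g$ be the maximal function of $|\nabla\varphi|$ on $\partial\Omega$. Since $\partial\Omega$ is connected and $\N$ is bounded, the Poincar\'e inequality gives, for almost all $y,z$,
$$|\varphi(y)-\varphi(z)|\le C\min\{1,|y-z|(g(y)+g(z))\}.$$
Hence, for $p>2$,
\begin{equation}\label{GN}
E_p(\varphi)\le C\int_{\partial\Omega}\int_0^\infty\frac{\min\{1,tg(y)\}^p}{t^3}\,dt\,dy\le C\int_{\partial\Omega}g^2\le C\int_{\partial\Omega}|\nabla\varphi|^2 .
\end{equation}

It remains to show that the exponent is optimal. Let $\Omega$ be the unit ball and write $x=(x_1,x_2,x_3,x'')$ with $x''\in\R^{n-3}$. Fix a smooth map $f:\R^2\to S^2$ of degree one which equals a constant $b$ outside the unit disc. For $r<\frac12$ and $x\in\partial\Omega$ put
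$$\varphi_r(x)=f\Big(\frac{(x_1,x_2)}{r-|x''|}\Big)\ \text{ if }|x''|<r\text{ and }x_3>0,\qquad\varphi_r(x)=b\ \text{ otherwise}.$$
Then $\varphi_r\in W^{1,2}(\partial\Omega,S^2)$ and, for $0<q\le2$,
$$\int_{\partial\Omega}|\nabla\varphi_r|^q\le C\int_{|x''|<r}(r-|x''|)^{2-q}\,dx''\le Cr^{n-1-q}.$$
By \eqref{hat}, $\varphi_r$ has an extension in $W^{1,2}(\Omega,S^2)$, so there is a minimizer $u_r$ with this trace. For fixed $x''$ with $|x''|<r$, the slice of $\Omega$ is a three dimensional ball, and $\varphi_r$ has degree $\pm1$ on its boundary. By Lemma \ref{capacity}, $u_r$ is continuous at each point of that boundary. So the slice contains a singular point, and $\Ha^{n-3}(\sing u_r)\ge cr^{n-3}$. For $q<2$ we let $r\to0$, and the theorem is proved. \hfill$\Box$

\section{Applications of the method}
We give two further uses of the arguments above. In the first the good balls also contribute, and their contributions are summed by a linear estimate. In the second we apply Lemma \ref{projection} to a periodic target.

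\subsection{Global estimates for the gradient}
For harmonic functions, a trace in $W^{1-1/q,q}$ gives a gradient in $L^q$. The example $x'/|x'|$ shows that minimizing maps need not have a gradient in $L^3$. Up to this exponent the linear theory persists.

\begin{thm}\label{gradient}
Let $\Omega$ be as in Theorem \ref{main}, let $\N$ be simply connected and let $u$ be minimizing with trace $\varphi$. Then
$$\int_\Omega|\nabla u|^q\le C(\Omega,\N,q)\int_{\partial\Omega}\int_{\partial\Omega}\frac{|\varphi(y)-\varphi(z)|^q}{|y-z|^{n-2+q}}\,dy\,dz\qquad\text{for }2<q<3,$$
and
$$\sup_{\lambda>0}\lambda^3\big|\{x\in\Omega:|\nabla u|>\lambda\}\big|\le C(\Omega,\N)\,E_3(\varphi).$$
\end{thm}

By \eqref{GN}, the last quantity is at most $C\int_{\partial\Omega}|\nabla\varphi|^2$.

Let $\Phi\in W^{1,2}(\Omega,\mathcal C)$ have trace $\varphi$. Extend $v=u-\Phi$ and $g=|\nabla\Phi|^2$ by zero, and set
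$$h(a,r)=r^{-n}\int_{B_r(a)}|v|^2,\qquad m(a,r)=r^{2-n}\int_{B_r(a)}g .$$
Note that $h\le C$. Use \eqref{star} with $w=u-\zeta v$, where $\zeta$ is a cut-off function between two concentric balls, and iterate as in Lemma \ref{truncated}. This gives
\begin{equation}\label{cacc2}
r^{2-n}\int_{\Omega\cap B_{r/2}(a)}|\nabla u|^2\le Ch(a,r)+Cm(a,r).
\end{equation}

\begin{lem}\label{decay}
There are $\kappa\in(0,\frac14)$ and $K\ge1$, depending only on $\Omega$ and $\N$, such that
$$h(a,\kappa r)\le\kappa^{3/2}h(a,r)+K^nm(a,Kr)\qquad\text{for all }a\in\partial\Omega,\ r\le1/K .$$
\end{lem}
\begin{proof}
Fix $\kappa$ and suppose that the inequality fails for $K=k$, for every $k$. After rescaling to $a=0$ and $r=1$, the domains converge locally to $\R^n_+$ and
\begin{equation}\label{fail}
\lambda_k^2:=\kappa^{-n}\int_{B_\kappa}|v_k|^2>\kappa^{3/2}\int_{B_1}|v_k|^2+k^2\int_{B_k}g_k .
\end{equation}
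Since $\lambda_k$ is bounded, a subsequence of $\Phi_k$ tends to a constant $b$ in $W^{1,2}_{loc}(\R^n_+)$. By \eqref{cacc2}, $\limsup_k\int_{B_L}|\nabla v_k|^2\le CL^{n-2}$ for each $L$. As in Lemma \ref{capacity}, a subsequence of $v_k$ converges in $L^2_{loc}(\R^n)$ to $(u-b)\mathbf 1_{\R^n_+}$, where $u$ satisfies the hypotheses of Lemma \ref{liouville}. Hence $\lambda_k\to0$.

By \eqref{fail} and \eqref{cacc2}, the energy of $u_k$ in $B_{1/2}$ is $O(\lambda_k^2)$ and that of $\Phi_k$ is $o(\lambda_k^2)$. So a subsequence of $v_k/\lambda_k$ converges weakly in $W^{1,2}(B_{1/2})$ to a function $V$ which vanishes on the lower half ball. The harmonic map equation gives $|\Delta u_k|\le C|\nabla u_k|^2$, and therefore $V$ is harmonic in $B_{1/2}^+$. By odd reflection and \eqref{fail},
$$1=\kappa^{-n}\int_{B_\kappa}|V|^2\le C(n)\kappa^2\int_{B_{1/2}}|V|^2\le C(n)\kappa^{1/2}.$$
This is false for small $\kappa$.
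\end{proof}

\noindent\textbf{Proof of Theorem \ref{gradient}:}
Let $2<q\le3$. By Gagliardo's trace theorem and projection onto $\mathcal C$, we can choose $\Phi$ so that $\int_\Omega|\nabla\Phi|^q$ is at most a constant times the double integral in the statement. For $q=3$ that integral is $E_3(\varphi)$.

Taking $w=\Phi$ in \eqref{star} and using the Poincar\'e inequality we get $\int|v|^2\le C\int g$. This bounds $h(a,r)$ for $r\ge\kappa/K$. Iterating Lemma \ref{decay} for smaller $r$, we obtain
$$h(a,r)\le C\sum_{j\ge0}2^{-3j/2}m(a,2^jr),\qquad0<r\le4\diam\Omega .$$
Together with \eqref{cacc2} this gives, for $x\in\Omega$,
\begin{equation}\label{Fbound}
F(x):=\fint_{B_{d(x)}(x)}|\nabla u|^2\le C\sum_{j\ge0}2^{j/2}A_j(x),\qquad A_j(x):=\fint_{B_{2^jd(x)}(x)}g .
\end{equation}

Since $\partial\Omega$ is compact and $C^1$, every ball $B_t\subset\R^n$ satisfies $|B_t\cap\{d<st\}|\le Cst^n$ for all $s>0$. In particular $d\ge ct$ on at least half of $B_t$. Let $Mg$ be the maximal function of $g$ and $t=2^jd(x)$. We have $A_j(x)\le CMg(z)$ for all $z\in B_t(x)$, and so
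$$A_j(x)^{q/2}\le Ct^{-n}\int_{B_t(x)\cap\{d\ge ct\}}(Mg)^{q/2}(z)\,dz .$$
In this integral $ct\le d(z)\le2t$. For a fixed $z$, the points $x$ which occur lie in $B_{Cd(z)}(z)\cap\{d\le C2^{-j}d(z)\}$, a set of measure at most $C2^{-j}d(z)^n$. By Fubini's theorem and the maximal theorem,
$$\|A_j\|_{L^{q/2}(\Omega)}\le C2^{-2j/q}\|g\|_{L^{q/2}}.$$
As $q<4$, the series in \eqref{Fbound} converges in $L^{q/2}$ and $\int_\Omega F^{q/2}\le C\int_\Omega|\nabla\Phi|^q$.

Put $F_i=\fint_{B_{d_i/2}(x_i)}|\nabla u|^2$. Then $F_i\le CF$ on $V_i$, so Lemma \ref{cover}(i) gives
\begin{equation}\label{sum}
\sum_id_i^{\,n}F_i^{q/2}\le C\int_\Omega|\nabla\Phi|^q .
\end{equation}
Moreover, for every $i$ and every $\lambda>0$,
$$\lambda^3\big|\{x\in V_i:|\nabla u|>\lambda\}\big|\le Cd_i^{\,n}F_i^{3/2}.$$
If $d_i^2F_i$ is small, this follows from Lemma \ref{known}(i). Otherwise $d_i^{\,n-3}\le Cd_i^{\,n}F_i^{3/2}$, and it follows from \eqref{universal} and Lemma \ref{known}(iii). Integrating the distribution function we also get $\int_{V_i}|\nabla u|^q\le Cd_i^{\,n}F_i^{q/2}$ for $q<3$. Summing over $i$ and using \eqref{sum} proves both assertions. \hfill$\Box$

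\subsection{Targets with infinite fundamental group}
\begin{thm}\label{counter}
There are a closed five dimensional manifold $\N$ and $c>0$ with the following property. For every large $\lambda$ there is a minimizing map $u$ from the unit ball $B\subset\R^3$ to $\N$, with smooth trace $\varphi$, such that
$$\int_{\partial B}|\nabla\varphi|^2\le12\pi\lambda^2\qquad\text{and}\qquad\#\sing u\ge c\lambda^3 .$$
\end{thm}

The target is built on a punctured torus. Related targets, modelled on skeleta of tori, were used by Detaille and Van Schaftingen (\cite{DV}) in the weak approximation problem.

\begin{proof}
\emph{The target.} Choose smooth nondecreasing functions $f_1,f_2$ on $[0,\infty)$ with $f_1'+f_2'>0$, such that $(f_1,f_2)(t)=(1,t)$ for $t\le\frac12$ and $(f_1,f_2)(t)=(t,1)$ for $t\ge2$. Let $0<\delta<\frac18$. For $e,\omega\in S^2$ and $j\in\Z^3$ define
\begin{align*}
J(y,e)&=(y,\delta e)&&\text{if }\dist(y,\Z^3)\ge2\delta,\\
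J(j+\delta t\omega,e)&=(j+\delta f_1(t)\omega,\ \delta f_2(t)e)&&\text{if }0<t\le3 .
\end{align*}
The closure $\N'$ of the image of $J$ is a smooth connected $\Z^3$-periodic hypersurface of $\R^3\times\R^3$. Its points $(y,z)$ satisfy $\dist(y,\Z^3)\ge\delta$. We take $\N=\N'/\Z^3$ with the induced metric.

The local Lipschitz constant of $J_0=J(\cdot,e_1)$ is at most $C\delta/|y-j|$ in $B_{2\delta}(j)$, with $C$ independent of $\delta$, and equals $1$ elsewhere. So the mean of its square is at most $1+C\delta^3$. Fix $\delta$ so that this is at most $\frac32$. Then every smooth map $H$ into $\R^3$ satisfies the pointwise bound
\begin{equation}\label{average}
\int_{[0,1]^3}\big|\nabla\big(J_0(H+\xi)\big)\big|^2\,d\xi\le\tfrac32|\nabla H|^2 .
\end{equation}

We check that \eqref{star} holds for $\N'$. By Lipschitz extension there is a Lipschitz function $T:[0,3]\times[0,2]\to[0,3]$ with $T(f_1(t),f_2(t))=t$, $T(3,\cdot)=3$ and $T=0$ on $[0,\frac32]\times\{0\}$. Set $P(y,z)=(y,\delta z/|z|)$ if $\dist(y,\Z^3)\ge3\delta$, and otherwise
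$$P(j+\delta s\omega,\ \delta s'e)=\big(j+\delta f_1(T(s,s'))\omega,\ \delta f_2(T(s,s'))e\big).$$
Let $X=\{y\in\Z^3\}\cup\{z=0,\ \dist(y,\Z^3)\ge3\delta/2\}$. This periodic set has codimension three and positive distance from $\N'$. Since $T(s,s')\le Cs'$ for $s\le\frac32$, the map $P$ is a locally Lipschitz retraction of $(\R^3\times B_{2\delta})\setminus X$ onto $\N'$ with $|\nabla P|\le C/\dist(\cdot,X)$. It moves points by a bounded amount. The proof of Lemma \ref{projection} now applies with $\mathcal C=\R^3\times\overline{B_\delta}$ and $Q=\R^3\times B_{2\delta}$.

\smallskip
\emph{Tangent maps have bounded energy.} Consider a minimizing map $B\to\N$ which is homogeneous of degree zero and smooth away from the origin. It lifts to a minimizing map $\psi=(\psi_1,\psi_2):B\to\N'$. Put $\Theta=\int_B|\nabla\psi|^2=\int_{\partial B}|\nabla\psi|^2$, and let $H$ be the harmonic extension of $\psi_1|_{\partial B}$. Expansion in spherical harmonics gives
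$$\int_B|\nabla H|^2\le\tfrac12\Theta,\qquad\int_{\partial B_r}|\nabla H|^2\le2\Theta\quad(r\le1).$$
For $s<\frac12$ let $\zeta(x)=\min\{1,(1-|x|)/s\}$ and
$$w_\xi=\zeta J_0(H+\xi)+(1-\zeta)\psi,\qquad\xi\in[0,1]^3 .$$
As in Lemma \ref{projection}, $w_\xi\in W^{1,2}$ for almost every $\xi$. It has the trace of $\psi$, and it takes values in $\N'$ on $B_{1-s}$. On the shell $B\setminus B_{1-s}$ we have $|J_0(H+\xi)-\psi|\le C+|H-\psi_1|$. Integration along rays shows that the integral of $|H-\psi_1|^2$ over the shell is at most $Cs^3\Theta$. We insert $w_\xi$ in \eqref{star} and average in $\xi$. By \eqref{average},
$$\Theta\le\tfrac34\Theta+C\big(s\Theta+s^{-1}\big).$$
Fixing $s$ small, we obtain $\Theta\le\Theta_0$, with $\Theta_0$ depending only on $\N$.

\smallskip
\emph{Counting the singular points.} By \eqref{average} there is $\xi$ such that $\partial B_\lambda(\xi)$ misses $\Z^3$ and $\varphi'(x)=J_0(\lambda x+\xi)$ has tangential energy at most $12\pi\lambda^2$ on $\partial B$. Let $\varphi$ be its projection to $\N$. The same formula gives a $W^{1,2}$ extension to $B$, so there is a minimizer $u$ with trace $\varphi$.

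By \cite{SU1} and \cite{SU2}, $u$ is smooth on $\overline B$ except at finitely many interior points $x_1,\dots,x_K$. At each of them a sequence of rescalings converges in $W^{1,2}$ to a tangent map of the kind just considered. So there are disjoint small balls $D_i$ about the $x_i$ with $\int_{\partial D_i}|\nabla u|^2\le\Theta_0+1$. Lift $u$ to $\N'$ on the simply connected set $\overline B\setminus\{x_1,\dots,x_K\}$, with boundary values $\varphi'$, and let $U$ be the first component of the lift.

The map $U$ omits the balls $B_\delta(j)$, $j\in\Z^3$. Its winding numbers are therefore constant on each of these balls, and
$$\wind(U|_{\partial B},j)=\sum_{i=1}^K\wind(U|_{\partial D_i},j).$$
The first component of $J_0$ is homotopic to the identity in $\R^3\setminus\Z^3$, so the left hand side equals $1$ for every $j\in\Z^3\cap B_\lambda(\xi)$. On the other hand, by the isoperimetric inequality,
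$$|B_\delta|\sum_{j\in\Z^3}|\wind(U|_{\partial D_i},j)|\le\int_{\R^3}|\wind(U|_{\partial D_i},y)|\,dy\le C(\Theta_0+1)^{3/2}.$$
Summing over $i$ gives $\#(\Z^3\cap B_\lambda(\xi))\le CK$, that is, $K\ge c\lambda^3$.
\end{proof}

\end{document}
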